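\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Thin}{\mathrm{Thin}}
\newcommand{\Sparse}{\mathrm{Sparse}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{The generalized KdV equation: almost periodic solutions with infinitely many phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $u_t+u_{xxx}+\Phi(u)_x=0$ on the real line with non-decaying initial data. For every real analytic $\Phi$ other than a polynomial of degree at most two, we construct smooth global solutions which are almost periodic in $x$ and in $t$, with infinitely many rationally independent frequencies in each variable. They accumulate at every non-degenerate periodic travelling wave, whatever its amplitude. The equation contains no external parameters and need not be close to an integrable one. This establishes, in the sense of KAM theory, a conjecture of Deift on perturbations of the KdV equation. The proof adds one phase at a time, by means of a Newton scheme and a multiscale analysis.
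\end{abstract}

\section{Introduction}

This paper is concerned with a conjecture of Deift \cite[Problem 1]{Deift} about almost periodic solutions of non-integrable perturbations of the Korteweg-de Vries (KdV) equation. We work with the generalized KdV equation
\begin{equation}\label{gKdV}
u_t+u_{xxx}+\Phi(u)_x=0,\qquad x,t,u\in\R,
\end{equation}
where $\Phi$ is real analytic. The KdV equation itself corresponds to $\Phi(u)=3u^2$.

\medskip

For KdV, smooth periodic data evolve almost periodically in time \cite{MT}. The same is true for small analytic quasi-periodic data with Diophantine frequencies \cite{DG,BDGL}, and for larger classes of reflectionless data \cite{BDGL,EVY}. These solutions have one phase for each gap in the spectrum of the Lax operator, so in general they fill tori of infinite dimension. Some restriction on the data is needed, since there are bounded almost periodic data for which almost periodicity is lost \cite{CKV}. The positive results all depend on inverse spectral theory. Deift conjectured that nevertheless, ``for (suitable) perturbations of KdV, the Cauchy problem with (suitable) almost periodic initial data $u_0(x)$, has a unique global solution $u(x,t)$, which evolves almost periodically in time'', and he presented this as the analogue of the classical KAM theorem.

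With periodic boundary conditions, KAM theory for KdV is well developed \cite{Kuksin,KP,BKM}. Tori of infinite dimension are harder to obtain. For Schr\"odinger and wave equations they were first constructed with the help of infinitely many external parameters \cite{B96,Poschel}. Results without such parameters are recent, see \cite{BGR} for Schr\"odinger equations and \cite{WY} for perturbations of the modified KdV equation.

Without spatial periodicity, the wave numbers are dense in $\R$ and much less is known. For \eqref{gKdV} and related equations with quasi-periodic data there are existence results locally in time, see e.g.\ \cite{DLX,Schippa}. The closest global results that we know of are due to Wang, who constructed small solutions of non-integrable Schr\"odinger equations which are spatially quasi-periodic standing waves \cite{W1}, or which are quasi-periodic with two frequencies in space and two in time \cite{W2}.

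\medskip

Our aim is to construct solutions of \eqref{gKdV} with infinitely many independent frequencies both in space and in time, for a fixed nonlinearity and without assuming that the solution is small.

\subsection{Statement of results}

By a periodic wave we mean a solution $u=U(kx+\omega t)$ of \eqref{gKdV}, where $k>0$ and $U$ has minimal period $2\pi$ and its maximum at $0$. Then $U$ is even and
\begin{equation}\label{wave}
k^2U''+\frac{\omega}{k}U+\Phi(U)=\beta
\end{equation}
for a constant $\beta$. The periodic waves form a three-dimensional analytic manifold with coordinates $(\omega/k,\beta,U(0))$. We write $\av$ for the mean value of a function on a torus.

\begin{assumptions}\label{ass}\
\begin{itemize}
\item[(a)] $\Phi$ is real analytic on $\R$, and $U^*(k^*x+\omega^*t)$ is a periodic wave;
\item[(b)] the map which sends a periodic wave to $(k,\omega,\av\Phi'(U))$ has non-zero Jacobian at this wave;
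\item[(c)] $\av\Phi'''(U^*)\neq0$.
\end{itemize}
\end{assumptions}

\begin{remark}\label{stokes}
Such waves exist whenever $\Phi'''\not\equiv0$. Choose $u_0$ with $\Phi''(u_0)\Phi'''(u_0)\neq0$. The small waves $U=u_0+2a\cos\theta+O(a^2)$ with mean $u_0$ satisfy
\[
-\frac{\omega}{k}+k^2-\av\Phi'(U)=a^2\left(\frac{\Phi''(u_0)^2}{6k^2}-\frac{\Phi'''(u_0)}{2}\right)+O(a^4).
\]
So (b) and (c) hold for small $a>0$, except possibly for one value of $k$. By analyticity they then hold outside a proper analytic subset of the whole connected family of periodic waves which contains these small ones.
\end{remark}

Let $\Z^\infty$ be the set of integer sequences with finite support, and let $e_1,e_2,\ldots$ be its standard basis. We regard $\Z^n$ as a subset of $\Z^{n+1}$ and of $\Z^\infty$.

\begin{theorem}\label{thm1}
Suppose that Assumptions \ref{ass} hold, and let $\delta>0$. There are real sequences $k=(k_i)_{i\geq1}$, $\omega=(\omega_i)_{i\geq1}$ and real coefficients $U_\ell=U_{-\ell}$ such that
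\begin{equation}\label{series}
u(x,t)=\sum_{\ell\in\Z^\infty}U_\ell\, e^{i\ell\cdot(\theta+kx+\omega t)}
\end{equation}
solves \eqref{gKdV} on $\R^2$ for every $\theta\in\mathbb T^{\mathbb N}$, and such that
\begin{itemize}
\item[(i)] the series and all its derivatives in $x$ and $t$ converge absolutely;
\item[(ii)] the $k_i$ are rationally independent, so are the $\omega_i$, and $U_{e_i}\neq0$ for all $i$;
\item[(iii)] $|k_1-k^*|$, $|\omega_1-\omega^*|$ and $\sum_\ell|U_\ell-U^*_\ell|$ are less than $\delta$.
\end{itemize}
\end{theorem}

By (ii), different $\theta$ give different initial data, so these solutions fill an invariant torus of infinite dimension. For the Cauchy problem we obtain the following.

\begin{theorem}\label{thm2}
Let $\Phi$ be real analytic and not a polynomial of degree at most two. There are smooth almost periodic initial data, not quasi-periodic, for which \eqref{gKdV} has a global solution that is almost periodic in $(x,t)$ together with all its derivatives. The solution is not quasi-periodic in $t$ for any $x$. It is the only classical solution with these data for which $u,u_x,u_{xx}$ are bounded on bounded time intervals.
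\end{theorem}

\begin{remark}
The theorems apply to $\Phi=3u^2+\mu f(u)$ for any $\mu\neq0$ and any analytic $f$ with $f'''\not\equiv0$, and to $\Phi=\pm u^p$ for integers $p\geq3$. Our data form a thin set: the $k_i$ grow and the $U_{e_i}$ decay very fast, at rates which we do not estimate. We make no claim about all small data with prescribed frequencies, as is possible for KdV \cite{BDGL}.
\end{remark}

We add one phase at a time, as in \cite{B96,Poschel,BGR}. Each addition uses a Newton scheme of Craig-Wayne-Bourgain type \cite{CW,Bbook}. The linear estimates rest on Cartan's lemma and on the semi-algebraic elimination of multiple resonances, two ideas from \cite{BGS,B07}. The two-dimensional spectral parameter and the separate treatment of its large values follow \cite{W2}.

The main difficulty is a shortage of parameters. The elimination requires both $k_{n+1}$ and $\omega_{n+1}$ to vary on a scale which does not shrink with the amplitude of the new phase, whereas a dispersion relation ties them together. For large $k_{n+1}$, this relation is $\omega_{n+1}\approx k_{n+1}^3-k_{n+1}\av\Phi'(U)$. We use the amplitude of the \emph{previous} phase to move $\av\Phi'(U)$, and this frees $\omega_{n+1}$. Assumption \ref{ass}(c) ensures that the new amplitude can play the same role at the next stage.

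\section{Lattice problem for the generalized KdV equation}\label{sec2}

We identify a function on $\mathbb T^n$ with its sequence of Fourier coefficients. We write $|\cdot|$ for the maximum norm of vectors and matrices, $B_R=\{\ell\in\Z^n:|\ell|\leq R\}$, $P_R$ for restriction to $B_R$, and $\delta_\ell$ for the unit sequence at $\ell$. Let
\[
\|v\|_s=\sum_\ell|v_\ell|e^{s|\ell|},\qquad \|v\|^*_s=\sum_\ell|v_\ell|e^{s|\ell|+|\ell|^{1/4}},\qquad \|v\|=\|v\|_0 .
\]
These are Banach algebra norms, and
\begin{equation}\label{gevrey}
\|v\|^*_{s/2}\leq e^{(2/s)^{1/3}}\|v\|_s .
\end{equation}
Taylor expansion around the analytic function $U^*$ gives $\delta_*>0$ and $C_0\geq1$, independent of $n$ and of small $s\geq0$, such that $\Phi,\ldots,\Phi'''$ act holomorphically, with bound $C_0$, on the ball of radius $2\delta_*$ around $U^*$ in each of these algebras. We take $\delta_*$ so small that $\av\Phi'''(U)\neq0$ for $\|U-U^*\|\leq\delta_*$. Put $\mathcal V=\{V:\|V\|_0^*\leq C_0\}$.

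Let $K$ be the $2\times n$ matrix with rows $k$ and $\omega$, so that $K\ell=(k\cdot\ell,\omega\cdot\ell)$. For $z=(\xi,\tau)$ set
\[
\jb\xi=(1+|\xi|^2)^{1/2},\qquad D(z)=\frac{\tau-\xi^3}{\jb\xi},\qquad \chi(z)=\frac{\xi}{\jb\xi}.
\]
The function $U(\theta+kx+\omega t)$ solves \eqref{gKdV} for all $\theta$ if
\[
F(U)_\ell:=D(K\ell)U_\ell+\chi(K\ell)\Phi(U)_\ell=0,\qquad\ell\in\Z^n .
\]
The map $F$ sends even sequences to odd ones. Its derivative is $T(0)$ with $V=\Phi'(U)$, where
\[
(T(z)v)_\ell=D(z+K\ell)v_\ell+\chi(z+K\ell)(V*v)_\ell .
\]
We call $K$ Diophantine if $|k\cdot\ell|\geq\gamma|\ell|^{-n}$ for all $\ell\in\Z^n\setminus\{0\}$. The constant $\gamma>0$ will be fixed at each stage.

\subsection{Resonances}

For real $z$, $K$ and a real sequence $V\in\mathcal V$, define
\[
h_N(z)=h_N(z;K,V)=\min_{\operatorname{supp}g\subset B_N}\left(\|T(z)g-\delta_0\|+e^{-N}\|g\|\right).
\]
The minimum is attained at a real $g$. It is continuous in $(z,K,V)$ and non-increasing in $N$, and
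\begin{equation}\label{stab}
h_N(z;K,\tilde V)\leq2h_N(z;K,V)\qquad\text{if }\|V-\tilde V\|\leq e^{-N}.
\end{equation}
By translation, $h_N(z+K\ell)\leq q\leq1$ provides a sequence $g$ supported in $\ell+B_N$ with $\|g\|\leq e^N$ and $\|T(z)g-\delta_\ell\|\leq q$. The choice $g=\delta_0/D(z)$ shows that $h_N\leq1/50$ outside
\[
\Sigma=\{z\in\R^2:|D(z)|\leq100\,C_0\}.
\]

We use the scales
\[
N_j=(3/2)^j,\qquad s_j=2^{-j},\qquad\e_j=e^{-4N_j}.
\]
Let $\Gamma=\Gamma_n\geq8(n+3)$ be the constant of Lemma \ref{moving} below, chosen strictly increasing in $n$, and let $\kappa=\kappa_n=\Gamma^{-7}/2$. Given $j$, we put $r_p=N_j^{\kappa\Gamma^p}$, and we let $j'$ and $j''$ be the least integers with
\[
N_{j'}^\kappa\geq j^2,\qquad N_{j''}^\kappa\geq N_{j'}^2 .
\]
Thus $r_7=N_j^{1/2}$ and $j',j''=O(\log j)$. The resonant set at scale $j$ is
\[
\mathcal R_j(K,V)=\{z\in\Sigma:h_{N_j}(z)>e^{-N_j^\kappa}\}.
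\]

\subsubsection*{Property $\Thin(j)$ of a pair $(K,V)$}
For every $\xi\in\R$, the set $\{\tau:(\xi,\tau)\in\mathcal R_j\}$ has measure at most $\jb\xi e^{-N_j^\kappa}$.

\subsubsection*{Property $\Sparse(j)$ of a pair $(K,V)$}
\begin{itemize}
\item[(a)] For every $z\in\Sigma$ there is $p\in\{1,2,3,6\}$ such that $h_{N_{j'}}(z+K\ell)\leq1/50$ whenever $2r_p<|\ell|\leq r_{p+1}$.
\item[(b)] $h_{N_{j'}}(K\ell)\leq1/50$ whenever $N_j\leq|\ell|\leq N_j^3$.
\end{itemize}

\subsection{Families of solutions}

An $n$-family consists of a bounded set $\Lambda\subset\R^{2n+1}$ of positive measure, whose points $\lambda=(K,\alpha)$ have Diophantine $K$, and of maps $U_j$, $j\geq j_0$, from $\Lambda$ to real even sequences on $\Z^n$. We require that for some $b\in\mathbb N$, $M>0$ and $\delta'<\delta_*$, and with $\rho_j=2^{-j^b}$, the following hold.

\subsubsection*{Conditions for an $n$-family}
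\begin{itemize}
\item[(a)] On the complex polydisc of radius $\rho_j$ around any point of $\Lambda$, the map $U_j$ has a holomorphic extension. The extension is even, is real at real points, and satisfies
\[
\|F(U_j)\|_{s_j}\leq\e_j,\quad\|U_j-U^*\|^*_{s_j}\leq\delta',\quad\|\partial_\lambda U_j\|^*_{s_j}\leq M,\quad|\partial_\alpha\av\Phi'(U_j)|\geq M^{-1}.
\]
\item[(b)] $\|U_{j+1}-U_j\|^*_{s_{j+1}}\leq\e_j^{3/4}$ on $\Lambda$. Hence $U(\lambda)=\lim U_j(\lambda)$ exists and $F(U(\lambda))=0$.
\item[(c)] On $\Lambda$, the pair $(K,\Phi'(U_j))$ satisfies $\Thin(j)$ for $j\geq j_0$, and $(K,\Phi'(U_{j'}))$ satisfies $\Sparse(j)$ for $j'\geq j_0$.
\item[(d)] For $\lambda\in\Lambda$ and $V=\Phi'(U(\lambda))$, the image under $T(0)$ of the finitely supported even sequences is dense in the odd sequences in $\ell^1$.
\end{itemize}

The next statement is the inductive step.

\begin{proposition}\label{add}
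Let an $n$-family be given, let $\lambda_*=(K_*,\alpha_*)\in\Lambda$ be a density point of $\Lambda$, and let $\delta>0$. There is an $(n+1)$-family whose frequency matrices $K^+$ and solutions $U^+$ all have the following properties. The first $n$ columns of $K^+$ differ from those of $K_*$ by less than $\delta$, we have $U^+_{e_{n+1}}\neq0$, and
\begin{equation}\label{close}
\sum_{\ell\in\Z^{n+1}}\Big(1+\sum_i(1+|K^+e_i|)|\ell_i|\Big)^n\,|U^+_\ell-U(\lambda_*)_\ell|<\delta .
\end{equation}
\end{proposition}

\section{Analysis of the linearized problem at large scales}\label{sec3}

In this section $n$, $\gamma$ and an upper bound for $|K|$ are fixed. The constants $C,c>0$, and the meaning of ``large'', depend only on these and on $C_0$.

\subsection{Gluing local inverses}

Let $R$ be large and $0\leq r\leq\sqrt R$. Write $T^\flat$ for $T(z)$ with $V$ replaced by $P_{\sqrt R}V$. Suppose that for each $\ell\in B_R$ we are given a sequence $g_\ell$ supported in $\ell+B_{\sqrt R}$. Define $G\delta_\ell=g_\ell$ and $E=P_RT^\flat G-I$ on $\ell^1(B_R)$. Assume that for some $q\geq1$,
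\begin{equation}\label{gluehyp}
\|g_\ell\|\leq q,\qquad\|E\delta_\ell\|\leq q\ \text{ for }|\ell|\leq r,\qquad\|E\delta_\ell\|\leq\tfrac12\ \text{ for }|\ell|>r .
\end{equation}
Then $A=I+E(I-P_r)$ has an inverse of norm at most $2$. We set
\[
Y=I+P_rA^{-1}EP_r\qquad\text{on }\ell^1(B_r).
\]

\begin{lemma}\label{glue}
If $z$ is real and $Y$ is invertible, then $h_R(z)\leq Cq^2(1+\|Y^{-1}\|)e^{-R^{1/8}}$.
\end{lemma}

\begin{proof}
Let $y=Y^{-1}\delta_0$ and $x=\delta_0-A^{-1}Ey$. Then $P_rx=y$, so that $(I+E)x=Ax+Ey=\delta_0$. Moreover $\|x\|\leq1+2q\|y\|$. The operator $E$ enlarges supports by at most $2\sqrt R$. The terms of order less than $\sqrt R/5$ in the Neumann series for $A^{-1}Ey$ are therefore supported in $B_{R/2}$, and
\[
\|x-P_{R/2}x\|\leq2q\|y\|\,2^{-\sqrt R/5}.
\]
Take $g=GP_{R/2}x$. Both $g$ and $T^\flat g$ are supported in $B_R$, so $T^\flat g-\delta_0=-(I+E)(x-P_{R/2}x)$. It remains to use $\|g\|\leq q\|x\|$ and $\|T(z)-T^\flat\|\leq C_0e^{-R^{1/8}}$.
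\end{proof}

\subsection{Large wave numbers}

For large $\xi$ the resonant set is close to a single curve, which moves slowly with the parameters.

\begin{lemma}\label{high}
Let $N=N_j$ be large, and suppose that $|k\cdot\ell|,|\tilde k\cdot\ell|\geq N^{-n-1}$ for $0<|\ell|\leq N$. If $z\in\mathcal R_j(K,V)$, $\tilde z\in\mathcal R_j(\tilde K,\tilde V)$, $|\xi|\geq N^{2n+3}$ and $|\tau-\tilde\tau|\leq1$, then
\[
|\xi-\tilde\xi|\leq\frac{C}{|\xi|}\left(|\tau-\tilde\tau|+|K-\tilde K|+\|V-\tilde V\|+e^{-N^\kappa}\right).
\]
\end{lemma}

\begin{proof}
Since both points lie in $\Sigma$, we have $|\xi-\tilde\xi|\leq1$. Write $D_\ell=D(z+K\ell)$, and use tildes for the quantities belonging to $(\tilde z,\tilde K,\tilde V)$. Expansion of the cube gives $|D_\ell|,|\tilde D_\ell|\geq|\xi|N^{-n-1}$ for $0<|\ell|\leq N$.

Apply Lemma \ref{glue} with $R=N$, $r=0$, $g_0=\delta_0$ and $g_\ell=\delta_\ell/D_\ell$. Here $q$ is a constant, and $Y$ is the number
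\[
Y=D(z)+\mu,\qquad\mu=(A^{-1}w)_0,\qquad w_\ell=\chi(z+K\ell)(P_{\sqrt N}V)_\ell .
\]
As $z$ and $\tilde z$ are resonant, the lemma forces $|Y|,|\tilde Y|\leq e^{-N^\kappa}$.

The number $\mu$ is a Lipschitz function, with constant $C$, of $V\in\ell^1$ and of the sequences $\chi(z+K\ell)$ and $1/D_\ell$ in the maximum norm. The gradients of $D$ and $\chi$ are $O(|\xi|)$ and $O(|\xi|^{-3})$ within distance $CN$ of $z$. In particular
\[
|D_\ell^{-1}-\tilde D_\ell^{-1}|\leq CN^{2n+3}|\xi|^{-1}(|z-\tilde z|+|K-\tilde K|).
\]
Consequently $|\mu-\tilde\mu|\leq C(|z-\tilde z|+|K-\tilde K|+\|V-\tilde V\|)$. On the other hand, $|D(z)-D(\tilde z)|\geq2|\xi||\xi-\tilde\xi|-|\tau-\tilde\tau|$. The claim follows by comparing $Y$ with $\tilde Y$.
\end{proof}

\subsection{Moving semi-algebraic sets}

A semi-algebraic set has complexity at most $d$ if it is described by at most $d$ polynomials of degree at most $d$. We use three standard facts, valid for a fixed number of variables and $d\geq2$ \cite{BPR,Bbook}.
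\begin{itemize}
\item A set defined from such sets by a fixed first order formula has complexity at most $d^C$.
\item Such a set has at most $d^C$ connected components.
\item A plane set of complexity at most $d$ with empty interior is a union of at most $d^C$ points and arcs, each arc being monotone in both coordinates.
\end{itemize}
The next lemma takes the place of the projection lemmas in \cite{Bbook,B07}. Its constants depend only on $n$.

\begin{lemma}\label{moving}
For all sufficiently large $\Gamma$ the following holds. Let $Q\subset\R^{2n}$ be a cube of side at most $1$, and let $d\geq2$, $0<\eta<1$. Let $S,\mathcal E\subset Q\times\R^2$ have complexity at most $d$, with fibres $S(K)$ and $\mathcal E(K)\subset[-d,d]^2$. Suppose that
\begin{equation}\label{lip}
|\xi-\tilde\xi|\leq|\tau-\tilde\tau|+|K-\tilde K|+\eta
\end{equation}
whenever $z\in S(K)$, $\tilde z\in S(\tilde K)$, $|z|,|\tilde z|>d$ and $|\tau-\tilde\tau|\leq1$. Let $\mathcal Y\subset\R^2$ have at most $\eta^{-1/\Gamma}$ elements.

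Then there is a set $Z\subset Q$ of measure at most $1/d$ with this property. If $K\in Q\setminus Z$, if $S_0(K):=S(K)\cap[-d,d]^2$ has area at most $\eta^2$, and if $\mathcal E(K)$ is covered by $d$ squares of side $\eta$, then
\[
(\mathcal E(K)+y+K\ell)\cap S(K)=\emptyset\qquad\text{for }y\in\mathcal Y,\quad d^\Gamma\leq|\ell|\leq\eta^{-1/\Gamma}.
\]
\end{lemma}

\begin{proof}
We may assume $\eta\leq d^{-\Gamma^2}$. We will choose first an integer $m$ and then a number $L$, both bounded by powers of $d$ independent of $\Gamma$. For $1\leq i\leq n$ and $p\in\{0,\ldots,m-1\}^2$, let $H_{i,p}$ be the matrix whose $i$-th column is $\eta p$ and whose other columns vanish.

We first remove the parameters at which the sets move fast. Let $\mathcal X$ be $\mathcal E$ or $S_0$, and let $H=H_{i,p}\neq0$. Let $Z'$ be the set of $K\in Q\cap(Q-H)$ for which $\mathcal X(K+H)$ has points at distance greater than $L\eta$ from $\mathcal X(K)$. Let $\zeta(K)$ be the lexicographic minimum of the closure of the set of these points. If $K$ and $K-H$ both belong to $Z'$, then
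\[
|\zeta(K)-\zeta(K-H)|\geq L\eta .
\]
On a line parallel to $H$, the set $Z'$ has at most $d^C$ components, and the bounded semi-algebraic function $\zeta$ has variation at most $d^C$. Each progression $K+\Z H$ therefore has at most $d^C(1+(L\eta)^{-1})$ points in $Z'$. Hence $|Z'|\leq d^Cm(\eta+L^{-1})$. For suitable $L$, the union of all the sets $Z'$ has measure at most $1/(2d)$.

Next, let $Z_{y,\ell}$ be the set of $K\in Q$ for which $\mathcal E(K)+y+K\ell$ meets $S(K)$. Its complexity is at most $d^C$, uniformly in $y$ and $\ell$. The set of $K\in Z_{y,\ell}$ with $K+H_{i,p}\notin Z_{y,\ell}$ thus has measure at most $d^Cm\eta$. For large $\Gamma$, the union of these sets over all $i,p,y,\ell$ has measure at most $1/(2d)$. Let $Z$ consist of everything removed so far.

Suppose now that $K$ is as in the statement and that $K\in Z_{y,\ell}$. Choose $i$ with $|\ell_i|=|\ell|$. For every $p$ we have $K+H_{i,p}\in Z_{y,\ell}$, so there is a point
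\[
z_p\in S(K+H_{i,p})\cap\big(\mathcal E(K+H_{i,p})+y+K\ell+\eta\ell_ip\big).
\]
For one of the $d$ squares covering $\mathcal E(K)$, with centre $w$ say, and for at least $m^2/d$ values of $p$, the point $z_p$ is within $(L+1)\eta$ of the grid point $w+y+K\ell+\eta\ell_ip$. The mesh of this grid is $\eta|\ell|\geq\eta d^\Gamma$.

By \eqref{lip}, at most one of these $z_p$ in each horizontal row has $|z_p|>d$. Each of the others is within $L\eta$ of $S_0(K)$. Because of the area bound, it is then within $(L+1)\eta$ of the boundary of $S_0(K)$. This boundary therefore meets the open square of side $\eta|\ell|$ centred at the grid point. A monotone arc meets at most $2m$ such squares. We conclude that $m^2/d\leq m+d^Cm$, which is false for a suitable choice of $m$.
\end{proof}

\subsection{Elimination of multiple resonances}

\begin{proposition}\label{elim}
Let $j$ be large. Let $Q\subset\R^{2n}$ be a cube of side $\varrho$, with $e^{-\sqrt j}\leq\varrho\leq N_{j'}^{-n-3}$. Let $K\mapsto V(K)\in\mathcal V$ be holomorphic on the concentric polydisc of radius $\varrho$ and real on $Q$. Let $\mathcal Y\subset\R^2$ contain $0$ and have at most $N_j^4$ elements.

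Then, outside a set of measure at most $N_j^{-\kappa/2}|Q|$, every Diophantine $K\in Q$ for which $(K,V(K))$ satisfies $\Thin(j')$ also satisfies $\Sparse(j)$ and
\begin{equation}\label{shifted}
h_{N_{j'}}(y+K\ell)\leq1/50\qquad\text{for }y\in\mathcal Y,\quad N_j\leq|\ell|\leq N_j^3 .
\end{equation}
\end{proposition}

\begin{proof}
Write $N=N_j$, $N'=N_{j'}$ and $\eta=e^{-j^2/10}$. Note that $N'$ and $1/\varrho$ are $N^{o(1)}$, and that $\eta^{-1/\Gamma}\geq N^4$. We may assume that $Q$ contains a Diophantine point. Then $|k\cdot\ell|\geq N'^{-n-1}$ on all of $Q$ for $0<|\ell|\leq N'$.

\emph{A semi-algebraic model.} Let $\tilde V(K)$ be the Taylor polynomial of degree $\lceil N'^2\rceil$ of $P_{N'^5}V(K)$ at the centre of $Q$. Then $\|\tilde V-V\|\leq e^{-N'}$ on $Q$. With $\tilde T$ the corresponding operator, put
\[
\tilde h(z,K)^2=\min_{\operatorname{supp}g\subset B_{N'}}\left(\|\tilde T(z)g-\delta_0\|_{\ell^2}^2+e^{-2N'}\|g\|_{\ell^2}^2\right).
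\]
By the normal equations, $\tilde h^2$ is a rational function of $(z,K)$ of degree at most $N'^C$. Comparison of norms, as in \eqref{stab}, gives $\tilde h/2\leq h_{N'}\leq N'^C\tilde h$. Let
\[
S(K)=\{z\in\Sigma:\tilde h(z,K)>2e^{-N'^\kappa}\}.
\]
This family has complexity $N^{o(1)}$. It is contained in $\mathcal R_{j'}(K,V(K))$, and $h_{N'}\leq1/50$ outside it.

Split $S$ into $S_{\rm lo}$, where $|z|\leq r_0/2$, and the remainder $S_{\rm hi}$. On $S_{\rm hi}$ we have $|\xi|\geq cN^{\kappa/3}$, while $V$ has Lipschitz constant $C/\varrho$ on $Q$. Lemma \ref{high} thus gives
\begin{equation}\label{lip2}
|\xi-\tilde\xi|\leq|\tau-\tilde\tau|+|K-\tilde K|+e^{-j^2}
\end{equation}
for $z\in S_{\rm hi}(K)$, $\tilde z\in S_{\rm hi}(\tilde K)$ and $|\tau-\tilde\tau|\leq1$. If $\Thin(j')$ holds at $K$, then $S(K)\cap[-N,N]^2$ has area at most $\zeta^2$, where $\zeta=e^{-j^2/3}$.

\emph{Two low resonances.} Let $X(K)\subset[-r_0,r_0]^2$ be the set of $v$ such that one of the coordinate projections of $S_{\rm lo}\cap(S_{\rm lo}-v)$ contains an interval of length $\eta$. Its complexity is $N^{o(1)}$.

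Assume $\Thin(j')$ at $K$, and let $S^+$ be the $\zeta$-neighbourhood of $S_{\rm lo}$. It lies within $2\zeta$ of the boundary of $S_{\rm lo}$, so $|S^+|\leq N\zeta$. The area of $S^+\cap(S^+-v)$ is at least $\eta\zeta$ for $v\in X(K)$, and its integral over $v$ equals $|S^+|^2$. Hence $|X(K)|\leq N^2\zeta/\eta\leq\eta^2$.

Apply Lemma \ref{moving} to $X$, with $d=r_0$ and $\mathcal E(K)=\mathcal Y=\{0\}$. After removal of a set of measure $1/r_0$, we have $K\ell\notin X(K)$ for $r_1\leq|\ell|\leq2r_4$. For these $\ell$, the set $S_{\rm lo}\cap(S_{\rm lo}-K\ell)$ is covered by $N^{o(1)}$ squares of side $\eta$.

\emph{Two high resonances.} Fix $\tau$, and $\ell$ with $r_1\leq|\ell|=|\ell_i|\leq2r_4$. Consider the set of $K$ for which $S_{\rm hi}\cap(S_{\rm hi}-K\ell)$ contains a point with ordinate $\tau$. If two such matrices differ only in $k_i$, then two applications of \eqref{lip2} give
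\[
|\ell|\,|k_i-\tilde k_i|\leq2|k_i-\tilde k_i|+2e^{-j^2}.
\]
So this set has measure at most $e^{-j^2}$. We integrate over $|\tau|\leq r_5$, sum over $\ell$, and use Markov's inequality. Outside a set of $K$ of measure $e^{-j^2/3}$, the projection of $S_{\rm hi}\cap(S_{\rm hi}-K\ell)\cap[-r_5,r_5]^2$ to the $\tau$-axis has measure at most $e^{-j^2/2}$ for each of these $\ell$. The projection has $N^{o(1)}$ components. By \eqref{lip2}, this intersection too is covered by $N^{o(1)}$ squares of side $\eta$.

\emph{A third resonance.} Let $\mathcal E(K)$ consist of $0$ and of all $z$ with $|z|\leq r_5$ such that, for some $\ell$ with $r_1\leq|\ell|\leq2r_4$, the points $z$ and $z+K\ell$ are both in $S_{\rm lo}$ or both in $S_{\rm hi}$. Its complexity is at most $r_4^{n+1}\leq r_5$. For the remaining $K$ it is covered by $r_5$ squares of side $\eta$. We apply Lemma \ref{moving} with $d=r_5$. After removal of a set of measure $1/r_5$,
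\begin{equation}\label{third}
(\mathcal E(K)+y+K\ell)\cap S(K)=\emptyset\qquad\text{for }y\in\mathcal Y,\quad r_6\leq|\ell|\leq N^3.
\end{equation}
In total we have removed measure at most $3N^{-\kappa}\leq N^{-\kappa/2}|Q|$. Since $0\in\mathcal E(K)$, we obtain \eqref{shifted}, which contains part (b) of $\Sparse(j)$.

For part (a), suppose that each of the annuli with $p=1,2,3$ contains a site $\ell$ with $z+K\ell\in S(K)$. Two of these sites, $\ell$ and $\tilde\ell$, give points of the same type, low or high, and $r_1\leq|\ell-\tilde\ell|\leq2r_4$. Both points lie in $\Sigma$, so their abscissas satisfy
\[
\tfrac12|k\cdot(\ell-\tilde\ell)|(\xi^2+\tilde\xi^2)\leq|\xi^3-\tilde\xi^3|\leq C(r_4+|\xi|+|\tilde\xi|).
\]
As $K$ is Diophantine, this gives $|z+K\ell|\leq Cr_4^{3n+3}\leq r_5$. Hence $z+K\ell\in\mathcal E(K)$, and by \eqref{third} the annulus with $p=6$ has the required property.
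\end{proof}

\subsection{The measure of the resonant set}

We use Cartan's estimate in the following form \cite[Lecture 11]{Levin}. Let $\Delta$ be holomorphic for $|t-t_0|\leq20\rho$, with $|\Delta|\leq e^L$ and $|\Delta(t_0)|\geq e^{-L}$, where $L\geq1$. Then
\begin{equation}\label{cartan}
\big|\{t\in\R:|t-t_0|\leq2\rho,\ |\Delta(t)|<e^{-H}\}\big|\leq C\rho\,e^{-cH/L}.
\end{equation}

\begin{proposition}\label{thin}
Let $j$ be large, and let $V,V',V''\in\mathcal V$ be real, with $\|V-V'\|\leq e^{-N_{j'}}$ and $\|V-V''\|\leq e^{-N_{j''}}$. If $(K,V')$ satisfies $\Sparse(j)$ and $(K,V'')$ satisfies $\Thin(j'')$, then $(K,V)$ satisfies $\Thin(j)$.
\end{proposition}

\begin{proof}
Write $N,N',N''$ for the three scales, and let $\rho=e^{-2N'}$. Fix $\xi$ and put $z(t)=(\xi,\xi^3+t\jb\xi)$, so that $\Sigma$ corresponds to $|t|\leq100C_0$. The operator $T(z(t))$ is affine in $t$, and its derivative has norm at most $CN$ on $\ell^1(B_N)$.

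Fix $t_1$ with $z(t_1)\in\Sigma$. Let $r=2r_p$ and $R=r_{p+1}$ be the radii which $\Sparse(j)$ provides for this point. For $r<|\ell|\leq R$, by \eqref{stab}, we can choose $g_\ell$ at scale $N'$ with $\|T(z(t_1))g_\ell-\delta_\ell\|\leq1/25$.

The set of $t$ for which $z(t)+K\ell\in\mathcal R_{j''}(K,V'')$ for some $\ell\in B_r$ has measure at most $N^Ce^{-N'^2}<\rho$. Take a real $t_0$ outside it with $|t_0-t_1|\leq\rho$. For $|\ell|\leq r$, choose $g_\ell$ at scale $N''$ with $\|T(z(t_0))g_\ell-\delta_\ell\|\leq1/25$.

With these fixed sequences, \eqref{gluehyp} holds with $q=e^{2N''}$ for all complex $t$ with $|t-t_0|\leq20\rho$. At $t_0$ we have $\|E\|\leq1/10$, and so $\|Y-I\|\leq1/5$. The holomorphic function $\Delta=\det Y$ therefore satisfies
\[
|\Delta|\leq e^{3N''\#B_r},\qquad|\Delta(t_0)|\geq2^{-\#B_r}.
\]
Take $H=r^{n+2}$ in \eqref{cartan}. Outside a subset of $[t_1-\rho,t_1+\rho]$ of measure $\rho e^{-r}$, Cramer's rule gives $\|Y^{-1}\|\leq e^{2H}$. Since $R^{1/8}\geq r_p^{n+3}$, Lemma \ref{glue} then yields $h_N\leq h_R\leq e^{-N^\kappa}$. We cover $[-100C_0,100C_0]$ by $C/\rho$ such intervals. The exceptional set has measure at most $Ce^{-r_1}\leq e^{-N^\kappa}$.
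\end{proof}

\section{Adding a phase}\label{sec4}

We now prove Proposition \ref{add}. Increasing $b$ preserves the conditions for an $n$-family, so we assume $b\geq4+2/\kappa_{n+1}$. We put
\[
A_j=j^{b-2},\qquad\tilde\rho_j=2^{-j^{b+1}} .
\]
For large $j$ we have $N_{j'}+1\leq A_j$, in dimension $n$ as well as in dimension $n+1$. The quantities $e^{A_j}$, $1/\tilde\rho_{j+1}$ and $e^{(2/s_j)^{1/3}}$ are all $\e_j^{-o(1)}$, and $e^{-s_jN_j^3/2}\leq\e_j^2$. Four large integers $J,\nu_0,J_1,J_2$ will be chosen, in this order.

\subsection{Preconditioners}\label{secpre}

From now on $T=T(0)$ and $V$ is even. Let $\ell\neq0$ and $d_\ell=\delta_\ell-\delta_{-\ell}$. We call a real even sequence $g$ a \emph{$j$-column} for $\ell$ at a real pair $(K,V)$ if it is supported within distance $A_j$ of $\{\ell,-\ell\}$ and
\[
\|g\|\leq e^{A_j},\qquad\|Tg-d_\ell\|\leq1/5 .
\]
If $h_N(K\ell)\leq1/25$ and $N+1\leq A_j$, we obtain a $j$-column by adding the corresponding local inverse to its reflection.

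\begin{lemma}\label{freeze}
Let $j$ be large and $0<|\ell|\leq N_j^3$. Let $g$ be a $j$-column for $\ell$ at $(K^0,V^0)$, where $\|V^0\|^*_{s_j}\leq C_0$. Let $(K,V)$ be a complex pair such that $|k-k^0|$, $\|V-V^0\|_{s_j}$, and the change of the diagonal $D$ on the support of $g$, are at most $e^{-2A_j}$. Then at $(K,V)$,
\[
\|Tg-d_\ell\|_{s_j}\leq\tfrac12\|d_\ell\|_{s_j},\qquad\|g\|_{s_j}\leq e^{A_j}\|d_\ell\|_{s_j}.
\]
\end{lemma}

\begin{proof}
The second bound is clear. At $(K^0,V^0)$, the sites within distance $2^j/10$ of $\pm\ell$ contribute at most $\frac15e^{1/10}e^{s_j|\ell|}$ to the first norm. The other sites contribute at most $C_0e^{2A_j-(2^j/20)^{1/4}}e^{s_j|\ell|}$. On passing to $(K,V)$, the factor $\chi$ in row $\tilde\ell$ changes by at most $C|\tilde\ell|e^{-2A_j}$, and the decay of $V^0$ absorbs the growth in $\tilde\ell$. So $Tg$ changes by at most $CN_j^3e^{-A_j}e^{s_j|\ell|}$.
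\end{proof}

Given such a sequence $g_\ell$ for each pair $\pm\ell$ in a symmetric subset of $B_{N_j^3}\setminus\{0\}$, we define $Gd_\ell=g_\ell$. For odd $x$ supported in that set,
\begin{equation}\label{pre}
\|TGx-x\|_{s_j}\leq\tfrac12\|x\|_{s_j},\qquad\|Gx\|_{s_j}\leq e^{A_j}\|x\|_{s_j}.
\end{equation}

Fix $j_1$ with $j_1'\geq j_0$. By condition (d), for $\ell\in\Z^n$ with $0<|\ell|\leq N_{j_1}$ we can fix finitely supported real even $g_\ell$ with $\|Tg_\ell-d_\ell\|\leq1/10$ at $(K_*,\Phi'(U(\lambda_*)))$. We call these the \emph{central columns}. For large $j$ they are $j$-columns at all nearby pairs. For $N_{j_1}<|\ell|\leq N_j^3$, $j$-columns are provided by \eqref{stab} and part (b) of $\Sparse(i)$, $j_1\leq i\leq j$.

\subsection{The extended equation}

Write $e=e_{n+1}$ and $\vartheta=\theta_{n+1}$, and write points of $\Z^{n+1}$ as $\ell=(\ell',m)$. We parametrize $K^+$ by its first $n$ columns $K$ and by
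\[
K^+e=(\nu,\nu^3-c\nu).
\]
In the rest of Section \ref{sec4}, $c$ denotes this parameter. We introduce an amplitude $a$ and an auxiliary parameter $\sigma$, and study
\[
\mathcal F(W):=F(W)-a\sigma\chi(K^+e)d_e=0 .
\]
In the end $\sigma=0$. Its purpose is that $\partial_\sigma W$ will invert the linearized equation at the resonant sites $\pm e$.

A \emph{cell} of generation $j$ is a dyadic cube of side $\tilde\rho_j$ in the real variables $(K,\nu,c,a)$. Its \emph{domain} is the complex polydisc in $(K,\nu,c,a,\sigma)$ of radius $4\tilde\rho_j$, centred at the lowest vertex of the cell and at $\sigma=0$. Its \emph{inner domain} has half this radius. The inner domain contains the domains of all subcells of later generations. A cell is \emph{symmetric} if $a=0$ at its lowest vertex. We only use symmetric cells and cells on which $a\geq5\tilde\rho_j$. On these we construct maps $W_j$, $j>J$.

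\subsubsection*{Conditions for $W_j$}
\begin{itemize}
\item[(a)] $W_j$ is holomorphic on the domain, even, real at real points, and $\|W_j-U^*\|_{s_j}\leq\delta_*$.
\item[(b)] $\|\mathcal F(W_j)\|_{s_j}\leq\e_j$.
\item[(c)] If the cell is symmetric, $W_j$ is invariant under $(a,\vartheta)\mapsto(-a,\vartheta+\pi)$, and it is independent of $\vartheta$ at $a=0$.
\end{itemize}
The factors $\jb\xi$ are not holomorphic. They only normalize the individual equations, so they do not affect the holomorphy of solutions.

We take $\nu$ close to $\nu_0$, and put $R_0=\nu_0^{1/(2n)}$. Consider the domain of a cell of generation $j+1$ which contains a point with Diophantine $K$. On it,
\begin{equation}\label{diag}
|D(K^+\ell)|\geq\tfrac\gamma2\nu_0^{1/2}\qquad\text{if }m\neq0,\quad\ell\neq\pm e,\quad|\ell|\leq N_j^3,\quad|\ell'|\leq\max(R_0,|m|).
\end{equation}
Indeed, with $p=k\cdot\ell'$, the numerator of $D(K^+\ell)$ is
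\[
(m-m^3)\nu^3-p(3m^2\nu^2+3m\nu p+p^2)-mc\nu+\omega\cdot\ell' .
\]
For $|m|\geq2$ the first term dominates. For $|m|=1$ the second does, because $|p|\geq\frac\gamma2\nu_0^{-1/2}$.

\subsection{The first approximation}

Here $o(1)$ refers to $J\to\infty$. Let $U^0(K,\alpha)$ be the extension of $U_J$ to the polydisc of radius $\rho_J$ around $\lambda_*$, and let $P=P_{N_J^3}$. By Section \ref{secpre}, there is a fixed $G$ which satisfies \eqref{pre} throughout this polydisc, for all odd $x=Px$ on $\Z^n$.

Let $F_a$ be the map $F$ in dimension $n$ with $\Phi(u)$ replaced by the average of $\Phi(u+2a\cos\vartheta)$ over $\vartheta$. In the norm $\|\cdot\|_{s_J}$,
\[
F_a(U^0+Gx)=F(U^0)+TGx+O(|a|^2+\|Gx\|_{s_J}^2).
\]
Since $e^{2A_J}\rho_J=o(1)$, the contraction principle gives a solution of $PF_a(U^0+Gx)=0$ for $|a|<\rho_J$, with $\|x\|_{s_J}\leq C(\e_J+|a|^2)$. It is holomorphic in $(K,\alpha,a)$ and even in $a$. Put $U^1=U^0+Gx$. The residual $F_a(U^1)$ is bounded in $\|\cdot\|_{s_J}$ and vanishes on $B_{N_J^3}$. Using also \eqref{gevrey}, we get
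\begin{equation}\label{U1}
\|F_a(U^1)\|_{s_{J+1}}\leq C\e_J^2,\qquad\big\|U^1|_{a=0}-U^0\big\|^*_{s_{J+1}}\leq\e_J^{3/4}.
\end{equation}

Next consider the bounded holomorphic function
\[
\mathcal C(K,\alpha,a)=a^{-1}\Phi(U^1+2a\cos\vartheta)_e=\av\Phi'(U^1)+\tfrac12a^2\av\Phi'''(U^1)+O(a^4),
\]
which is even in $a$. At $a=0$ and near $\lambda_*$, its derivatives in $(K,\alpha)$ are bounded and $|\partial_\alpha\mathcal C|\geq1/(2M)$, uniformly in $J$. Let $c_*=\mathcal C(\lambda_*,0)$. The equation
\begin{equation}\label{tune}
\mathcal C(K,\alpha,a)=c+\sigma
\end{equation}
then has a holomorphic solution $\alpha(K,c,a,\sigma)$ on the polydisc of radius $\rho_J^3$ around $(K_*,c_*,0,0)$.

Our \emph{first cell} is the symmetric cell of generation $J+1$ containing $(K_*,\nu_0,c_*,0)$. Since $\tilde\rho_{J+1}\ll\rho_J^3$, we can define on its domain
\[
W=U^1\big(K,\alpha(K,c,a,\sigma),a\big)+2a\cos\vartheta .
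\]
The rows of $\mathcal F(W)$ with $m=0$ are those of $F_a(U^1)$. The rows $\pm e$ vanish by \eqref{tune}. The remaining rows are $\chi(K^+\ell)\Phi(W)_\ell$, and those outside $B_{N_J^3}$ contribute at most $C\e_J^2$ to the norm $\|\cdot\|_{s_{J+1}}$. We set
\[
W_{J+1}=W-\sum_{m\neq0,\ \ell\neq\pm e,\ |\ell|\leq N_J^3}\frac{\mathcal F(W)_\ell}{D(K^+\ell)}\,\delta_\ell .
\]
By \eqref{diag}, this finite sum tends to $0$ uniformly as $\nu_0\to\infty$. So for large $\nu_0$, conditions (a)--(c) hold for $W_{J+1}$.

Finally, $\av\Phi'(W)=\av\Phi'(U^1)+a^2\av\Phi'''(U^1)+O(a^4)$. With \eqref{tune} this becomes
\begin{equation}\label{twist0}
\av\Phi'(W)=c+\sigma+\tfrac12a^2\big(\Theta+o(1)\big),\qquad\Theta=\av\Phi'''(U(\lambda_*))\neq0 .
\end{equation}
This is where Assumption \ref{ass}(c) enters.

\subsection{The Newton step}

\begin{lemma}\label{newton}
Let $j>J$, let $W_j$ satisfy (a)--(c) on a cell, and take a subcell of generation $j+1$. Suppose that on its domain \eqref{pre} holds, with $V=\Phi'(W_j)$, for odd $x$ supported in $B_{N_j^3}\setminus\{\pm e\}$. Suppose that each $g_\ell$ is a scalar multiple of a fixed real sequence, and that in the symmetric case it is supported in $\{|m|=|\ell_{n+1}|\}$. Then there is a holomorphic, even $W_{j+1}$ on this domain, real at real points, which satisfies (b), (c) and
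\begin{equation}\label{incr}
\|W_{j+1}-W_j\|^*_{s_{j+1}}\leq\e_j^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be restriction to $B_{N_j^3}\setminus\{\pm e\}$, and write $\mathcal F=\mathcal F(W_j)$. Put
\begin{equation}\label{solve}
v^1=-G(PTG)^{-1}P\mathcal F,\qquad\mu=\frac{(\mathcal F+Tv^1)_e}{\chi(K^+e)},\qquad v=v^1-\frac\mu a\,\partial_\sigma W_j .
\end{equation}
The sequence $v^1$ solves a finite linear system with holomorphic coefficients in a fixed space. So $v^1$ and $\mu$ are holomorphic. By \eqref{pre}, both $\|\mathcal F+Tv^1\|_{s_j}$ and $|\mu|$ are at most $C\e_j$.

In the symmetric case $v^1$ has the two properties in (c). Hence $\mu$ is odd in $a$, the quotient $\mu/a$ is holomorphic, and $v$ has the properties in (c) as well. The maximum principle gives $|\mu/a|\leq C\e_j/\tilde\rho_{j+1}$. In the other case the same bound holds because $|a|\geq\tilde\rho_{j+1}$.

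Differentiating the definition of $\mathcal F$, we find $T\partial_\sigma W_j=a\chi(K^+e)d_e+\partial_\sigma\mathcal F$. Therefore
\[
\mathcal F+Tv=(I-P_{N_j^3})(\mathcal F+Tv^1)-\frac\mu a\,\partial_\sigma\mathcal F .
\]
By Cauchy's estimate, $\|v\|_{s_j}\leq\e_j^{1-o(1)}$ and $\|\mathcal F+Tv\|_{s_{j+1}}\leq\e_j^{2-o(1)}$. Let $W_{j+1}=W_j+v$. Since $|\chi|\leq1$, the nonlinear remainder is $O(\|v\|_{s_j}^2)$. This proves (b), because $\e_{j+1}=\e_j^{3/2}$, and \eqref{gevrey} gives \eqref{incr}.
\end{proof}

The increments \eqref{incr} add up to $o(1)$ and $\delta'<\delta_*$, so the bound in (a) persists along the iteration. They remain summable after division by any fixed power of $\tilde\rho_{j+1}$. From \eqref{twist0}, Cauchy's estimate and the parity in (c), we obtain on all inner domains, uniformly in $j$,
\begin{equation}\label{twist}
a^{-1}\partial_a\av\Phi'(W_j)=\Theta+o(1),\qquad a^{-1}(W_j)_e=1+o(1),\qquad\|\partial W_j\|^*_{s_j}\leq C_J .
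\end{equation}
Here $\partial$ is any first derivative in $(K,\nu,c,a,\sigma)$, and $C_J$ does not depend on $j$, $J_1$ or $J_2$. On symmetric cells, \eqref{U1} also gives
\begin{equation}\label{azero}
\big\|W_j|_{a=0}-U_J(\lambda_*)\big\|^*_{s_j}=o(1).
\end{equation}

\subsection{Iteration at zero amplitude}\label{seczero}

We first run the iteration on symmetric cells only. Section \ref{sec3} is then needed only in dimension $n$, where its constants do not depend on $\nu_0$.

Let $\Lambda^0_J$ be the set of $(K,\nu,c)$ in the face $a=0$ of the first cell for which $\lambda=(K,\alpha(K,c,0,0))$ belongs to $\Lambda$. The map $(K,c)\mapsto\lambda$ is bi-Lipschitz uniformly in $J$, and $\lambda_*$ is a density point. So for large $J$ the set $\Lambda^0_J$ fills at least half of this face. On it we put
\[
V_i^0=\Phi'(U_i(\lambda))\quad(j_0\leq i\leq J),\qquad V^0_i=\Phi'(W_i)|_{a=\sigma=0}\quad(i>J).
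\]
These are sequences on $\Z^n$, and they lie in $\mathcal V$ by \eqref{azero}. We may assume $j_0$ to be large. Condition (b) for the family, \eqref{U1} and \eqref{incr} then give $\|V^0_j-V^0_i\|\leq\frac12e^{-N_i}$ for $j\geq i$.

Let $j>J$. Suppose that $W_j$ is defined on the symmetric cells of generation $j$ which meet $\Lambda^0_{j-1}\times\{0\}$, and that $(K,V^0_i)$ satisfies $\Thin(i)$ on $\Lambda^0_{j-1}$ for $i<j$.

If $j'\leq J$, then $(K,V^0_{j'})$ satisfies $\Sparse(j)$ by condition (c) for the family, and we set $\Lambda^0_j=\Lambda^0_{j-1}$. If $j'>J$, we apply Proposition \ref{elim} to $V^0_{j'}$ in each cell of generation $j'$, for each fixed $(\nu,c)$, with
\[
\mathcal Y=\{mK^+e:|m|\leq N_j^3\}.
\]
We let $\Lambda^0_j$ be the part of $\Lambda^0_{j-1}$ where its conclusions hold. These are closed conditions on each cell, so Fubini's theorem applies, and we lose at most a fraction $N_j^{-\kappa_n/2}$ of the face. In both cases Proposition \ref{thin} gives $\Thin(j)$ for $(K,V^0_j)$.

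Now take a symmetric cell of generation $j+1$ containing a point of $\Lambda^0_j\times\{0\}$. We construct the columns for Lemma \ref{newton}.
\begin{itemize}
\item For $m=0$, we use the $j$-columns of Section \ref{secpre} at this point.
\item For the sites in \eqref{diag}, we use $g_\ell=(\delta_\ell+\delta_{-\ell})/D(K^+\ell)$. These satisfy the required bounds directly on the whole domain.
\item The remaining sites have $|\ell'|=|\ell|>R_0$. Let $i\leq j$ be the least index with $N_i^3\geq|\ell'|$. Then $i'>J$ because $\nu_0$ is large, and \eqref{shifted} at scale $i$ provides a $j$-column.
\end{itemize}
Lemma \ref{freeze} applies to the first and the third kind. Indeed, over the domain $\Phi'(W_j)$ varies by at most $C\tilde\rho_{j+1}/\tilde\rho_j$, and the relevant diagonal entries vary by at most $N_j^C\tilde\rho_{j+1}$. For the third kind we use here that $\nu_0\leq N_j^{6n}$. All columns have the required supports, so Lemma \ref{newton} defines $W_{j+1}$.

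This completes the induction. The set $\Lambda^0=\bigcap_j\Lambda^0_j$ has positive measure.

\subsection{Iteration at positive amplitude}

With $J$ and $\nu_0$ fixed, we replace $\Lambda^0$ by a subset of positive measure on which $K^+$ is Diophantine in dimension $n+1$, with a uniform constant. From now on $\kappa$, $j'$ and $j''$ refer to dimension $n+1$. We choose $J_1$ so large that $J_1'>J$ and that Section \ref{sec3} applies in this dimension for $j\geq J_1$. Then we choose $J_2>J_1$ so large that $a_0=\tilde\rho_{J_2}/4$ satisfies $C_Ja_0\leq\e_{J_1}$.

The parameter set is now $\Lambda^0\times[a_0,2a_0]$. For $j\leq J_2$ it is covered by symmetric cells, on which $W_j$ has already been constructed. For $j>J_2$, the cells which meet it have $a\geq5\tilde\rho_j$. Let $V_j=\Phi'(W_j)|_{\sigma=0}$. By \eqref{incr}--\eqref{azero}, on the parts of the inner domains where $|a|\leq3a_0$,
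\begin{equation}\label{ball}
\|W_j-U^*\|^*_{s_j}\leq\delta'+o(1)<\delta_* .
\end{equation}

For $J<i\leq J_1$ we have $\|V_i-V^0_i\|\leq C\e_{J_1}$. By \eqref{stab}, the function $h_{N_i}$ for $(K^+,V_i)$ is at most twice the function $h_{N_i}$ for $(K,V^0_i)$. Since $\kappa_{n+1}<\kappa_n$, the pair $(K^+,V_i)$ satisfies $\Thin(i)$. This starts the multiscale analysis in the new dimension.

For $j\geq J_1$ we proceed by induction. The change of variables $(K,\nu,c)\mapsto K^+$ is biholomorphic, with bounds depending on $\nu_0$. For fixed $a$, we can therefore cover the image of a cell of generation $j'$ by cubes of side $\tilde\rho_{j'}/C$, of comparable total volume, whose polydiscs lie in the image of the inner domain. Proposition \ref{elim} with $\mathcal Y=\{0\}$ gives $\Sparse(j)$ for $(K^+,V_{j'})$, and Proposition \ref{thin} gives $\Thin(j)$ for $(K^+,V_j)$. For each $a$ the total loss of measure is at most $C\sum_{j\geq J_1}N_j^{-\kappa/2}$, with $C$ independent of $J_1$ and $J_2$. This is less than $|\Lambda^0|/2$ for large $J_1$.

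For $j\geq J_2$ we must also construct $W_{j+1}$ on the cells which contain a surviving point. For $|\ell|\leq N_{J_1}$, the three kinds of columns in Section \ref{seczero} are still available, because $\|V_j-V^0_i\|\leq e^{-N_i}$ for $i\leq J_1$. For larger $|\ell|$ we use part (b) of $\Sparse(i)$, $J_1\leq i\leq j$. Lemmas \ref{freeze} and \ref{newton} then apply as before.

A set of positive measure survives all steps. By the Borel-Cantelli lemma, it has a subset of positive measure whose points are at distance at least $\tilde\rho_j/j^2$ from the boundary of their cell of generation $j$, for all $j$ beyond a fixed index. Let $\Lambda^+$ be this subset in the coordinates $(K^+,a)$, and let $U_j^+=W_j|_{\sigma=0}$ for large $j$.

We claim that this is an $(n+1)$-family, with $a$ in the role of $\alpha$ and $b+2$ in the role of $b$. Condition (a) follows from \eqref{twist} and \eqref{ball}, condition (b) is \eqref{incr}, and (c) has just been proved. For (d), let $f$ be odd and finitely supported, and replace $\mathcal F$ by $-f$ in \eqref{solve}. The proof of Lemma \ref{newton} gives an even $v$ with
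\[
\|v\|_{s_j}\leq\e_j^{-o(1)},\qquad\|Tv-f\|\leq\e_j^{1-o(1)} .
\]
Replacing $V_j$ by its limit changes $Tv$ by at most $\e_j^{3/4-o(1)}$. We truncate $v$ and let $j\to\infty$.

By \eqref{twist}, $U^+_e\neq0$. Finally we split
\[
U^+-U(\lambda_*)=\big(W_{J_2}|_{a=\sigma=0}-U(\lambda_*)\big)+\big(U^+-W_{J_2}|_{a=\sigma=0}\big).
\]
The first term is supported in $\Z^n$, where the weight in \eqref{close} does not involve $\nu_0$. By \eqref{azero} its norm $\|\cdot\|^*_0$ is small for large $J$. The second has norm at most $2C_Ja_0+2\e_{J_2}^{3/4}$, and $J_2$ is chosen after $\nu_0$. This gives \eqref{close} and completes the proof of Proposition \ref{add}.

\section{Proof of the results}

\subsection{The periodic waves form a $1$-family}

By Assumption \ref{ass}(b), the waves near $U^*$ depend analytically on $\lambda=(k,\omega,\alpha)$, where $\alpha=\av\Phi'(U)$. Let $\Lambda$ be a small cube around the parameters of $U^*$, and let $U_j=U(\lambda)$ for all $j$. Conditions (a) and (b) are immediate.

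For (c), let $z(t)=(\xi,\xi^3+t\jb\xi)$ and $D_\ell(t)=D(z(t)+K\ell)$. Since
\[
|(\xi+k\ell)^3-\xi^3|\geq\tfrac12k|\ell|\big(\xi^2+(\xi+k\ell)^2\big),
\]
we have $|D_\ell(t)|\to\infty$ as $|\ell|\to\infty$, uniformly for real $\xi$ and bounded complex $t$. This gives $\Sparse(j)$ for large $j$.

It also gives a constant $\rho\geq100C_0$ such that $|D_\ell(i\rho)|\geq100C_0$ for all $\ell$ and $\xi$: use the real part for large $|\ell|$, and the imaginary part for the other $\ell$. Choose $r$ such that $|D_\ell(t)|\geq100C_0$ for $|\ell|>r$ and $|t|\leq21\rho$. In Lemma \ref{glue} take $R=N_j$ and
\[
g_\ell=\delta_\ell/D_\ell(i\rho)\quad(|\ell|\leq r),\qquad g_\ell=\delta_\ell/D_\ell(t)\quad(|\ell|>r).
\]
Then $q$ and the size of $Y$ are bounded. The function $\det Y$ is holomorphic and bounded for $|t-i\rho|\leq20\rho$, and bounded below at $t_0=i\rho$. Now \eqref{cartan} with $H=N_j^{1/10}$ gives $\Thin(j)$ for large $j$.

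For (d), consider the map
\[
(v,\beta')\mapsto\Big(k^2v''+\frac\omega kv+\Phi'(U)v-\beta',\ \av(\Phi''(U)v)\Big)
\]
on even periodic $v\in H^2$ and $\beta'\in\R$, with values in even $L^2$ functions times $\R$. It is Fredholm of index zero. Let $(v,\beta')$ be in its kernel. Then $v(kx)$ is the variation of the solution of \eqref{wave}, written in the variable $x$, along the tangent vector $(0,\beta',v(0))$. Since $v'(\pi)=0$ and $U''(\pi)\neq0$, the variation of the period vanishes. So $k$, $\omega$ and $\alpha$ are all stationary, and the tangent vector is zero.

The map is therefore onto. It follows that every finitely supported odd sequence equals $Tv$ for a smooth even $v$. Truncating $v$ gives (d).

\subsection{Proof of Theorem \ref{thm1}}

We apply Proposition \ref{add} repeatedly, starting from the $1$-family above. In the $n$-family we pick a density point at which the entries of $k^{(n)}$ are rationally independent, and so are those of $\omega^{(n)}$. Almost every point qualifies. Let $U^{(n)}$ be the corresponding solution. For $n=1$ we take the point so close to the given wave that (iii) holds with $\delta/2$. Note that $U^{(1)}_{e_1}>0$, since $U^{(1)}$ decreases on $(0,\pi)$.

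We choose the tolerances $\delta_n$ in Proposition \ref{add} successively, in such a way that $\sum_{i\geq n}\delta_i$ is smaller than each of the numbers
\[
1,\qquad\frac\delta2,\qquad\frac{|U^{(n)}_{e_n}|}{2},\qquad\frac{|k^{(n)}\cdot\ell|}{2n^2},\qquad\frac{|\omega^{(n)}\cdot\ell|}{2n^2}\qquad(\ell\in\Z^n,\ 0<|\ell|\leq n).
\]
Then $k_i^{(n)}\to k_i$, $\omega_i^{(n)}\to\omega_i$ and $U^{(n)}\to U$, and the limits satisfy (ii) and (iii). By \eqref{close}, for every $p$ the convergence $U^{(n)}\to U$ holds in $\ell^1(\Z^\infty)$ with the weight
\[
\Big(1+\sum_i(1+|k_i|+|\omega_i|)|\ell_i|\Big)^p .
\]
This gives (i). By dominated convergence, the solutions $U^{(n)}(\theta+k^{(n)}x+\omega^{(n)}t)$ tend to \eqref{series} locally uniformly, together with all their derivatives. Hence \eqref{series} solves \eqref{gKdV}, and Theorem \ref{thm1} is proved.

\subsection{Proof of Theorem \ref{thm2}}

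By Remark \ref{stokes}, Theorem \ref{thm1} applies. The solution \eqref{series} and its derivatives are almost periodic by (i). By (ii), every $k_i$ is a frequency of $u(\cdot,t)$ and every $\omega_i$ is a frequency of $u(x,\cdot)$. So neither function is quasi-periodic.

For uniqueness we use a weighted energy estimate in the manner of Kato \cite{Kato}. Let $w$ be the difference of two solutions in the stated class with the same initial data. On a bounded time interval, $w_t+w_{xxx}+(qw)_x=0$ with $q$ and $q_x$ bounded. Let $\varphi(x)=\operatorname{sech}(x/L)$ with $L\geq1$, and let $y(t)=\int w^2\varphi\,dx$. Then
\[
y'=\int(2ww_{xx}-w_x^2+qw^2)\varphi'\,dx-\int q_xw^2\varphi\,dx .
\]
We have $|\varphi'|\leq\varphi/L$ and $\int|ww_{xx}|\varphi\,dx\leq C\sqrt{Ly}$. Integration by parts gives $\int w_x^2\varphi\,dx\leq C\sqrt{Ly}+Cy$. Therefore
\[
|y'|\leq Cy+C\sqrt{y/L}\leq Cy+C/L .
\]
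As $y(0)=0$, Gronwall's inequality gives $y\leq C/L$. Letting $L\to\infty$, we find $w=0$, and the proof of Theorem \ref{thm2} is complete.

\end{document}
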